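# Bourgain's projection theorem without transversality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain's discretized projection theorem, extended to higher rank by He, says that most $m$-dimensional projections of a non-concentrated set $A\subset\mathbb R^d$ are polynomially larger than $|A|^{m/d}$. He's theorem assumes that the random projection has maximal rank on each fixed subspace, which fails for many natural families. We prove the theorem under the optimal hypothesis: the random projection has rank greater than $\frac md\dim S$ on each proper nonzero subspace $S$. This characterizes the measures on the Grassmannian for which the theorem holds, and settles a problem left open by Bénard and He. It applies to the orbit of every proper nonzero subspace in every irreducible representation of an absolutely simple Lie group.

## 1. Introduction

Fix integers $0<m<d$. Write $\pi_V$ for orthogonal projection onto $V$, and give $\mathrm{Gr}(d,m)$ the metric $\|\pi_V-\pi_{V'}\|$. Let $|E|_\rho$ be the least number of closed $\rho$-balls covering $E$.

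For a nonempty $\delta$-separated set $A\subset B(0,1)\subset\mathbb R^d$, define the exceptional set
$$\mathcal E(A,\varepsilon)=\big\{V:\ \exists A'\subset A,\ |A'|\ge\delta^\varepsilon|A|,\ |\pi_VA'|_\delta\le\delta^{-\varepsilon}|A|^{m/d}\big\}.$$
A *supercritical projection theorem* for a probability measure $\sigma$ on $\mathrm{Gr}(d,m)$ asserts that $\sigma(\mathcal E(A,\varepsilon))\le\delta^\varepsilon$. There are two evident obstructions.

First, $A$ may fill a ball. We call a set $A$ as above **$\kappa$-diffuse** if
$$|A\cap B(x,\delta|A|^{1/d})|\le\delta^\kappa|A|\qquad\text{for all }x.$$

Second, $A$ may fill a subspace $S$ with $\dim\pi_VS\le\frac md\dim S$. Let $\operatorname{rk}_\rho(V,S)$ be the number of singular values of $\pi_V|_S$ exceeding $\rho$, and define the thickened pencil
$$\mathcal P_\rho(S)=\big\{V:\operatorname{rk}_\rho(V,S)\le\tfrac md\dim S\big\}.$$
We prove that there are no other obstructions.

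### Previous results

Bourgain [3] proved a supercritical theorem for $m=1$, and He [8] proved one for all $m$. Shmerkin [12] reduced the hypothesis on $A$ to a single scale. These results require *transversality*: for each $S$, the event $\operatorname{rk}_\rho(V,S)<\min(m,\dim S)$ must have polynomially small probability. Under a stronger, local form of transversality, Cohen, Shmerkin, Wang and Zakharov [4] recently obtained the full Marstrand bound.

Bénard, He and Zhang [2] treat families that reduce to the transverse case by taking sums or intersections of independent copies of $V$. Particular non-transverse families are treated, with additional hypotheses on $A$ or additional alternatives, by Ren [11, Theorem 3.3] and in the announcement of Lindenstrauss, Mohammadi and Yang [10].

For general families, the best known result is the *subcritical* theorem of Bénard and He [1, Theorem 4.1], which follows work of Gan [5]. It gives $|A|^{m/d}$ with a small loss, assuming non-concentration near the pencils $\{\dim\pi_VS<\frac md\dim S\}$. Bénard and He identify transversality as the major obstacle in applications to homogeneous dynamics. They show that it fails for the Borel subalgebras of $\mathfrak{sl}_3(\mathbb R)$ and for the highest weight spaces of $\mathfrak{so}(n,1)$ with $n\ge7$ odd. They leave open the problem of a general supercritical theorem [1, §1.2].

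### New results

**Theorem 1.** *For every $\kappa>0$ there are $\varepsilon,\delta_0>0$, depending only on $d,m,\kappa$, such that the following holds for $\delta<\delta_0$. Suppose that a probability measure $\sigma$ on $\mathrm{Gr}(d,m)$ satisfies*
$$\sigma(\mathcal P_\rho(S))\le\delta^{-\varepsilon}\rho^\kappa\qquad(\delta\le\rho\le1,\quad 0\ne S\subsetneq\mathbb R^d).$$
*Then $\sigma(\mathcal E(A,\varepsilon))\le\delta^\varepsilon$ for every $\kappa$-diffuse set $A$.*

We deduce this from a statement in which only finitely many projections need to be non-degenerate. Call $V_1,\dots,V_N\in\mathrm{Gr}(d,m)$ **$\rho$-stable** if
$$\sum_{i=1}^N\operatorname{rk}_\rho(V_i,S)>\frac{Nm}{d}\dim S\qquad(0\neq S\subsetneq\mathbb R^d).$$

**Theorem 2.** *For every $N$ and $\kappa>0$ there are $\varepsilon,\delta_0>0$ such that the following holds for $\delta<\delta_0$. Let $A$ be $\kappa$-diffuse, and let $V_1,\dots,V_N$ be $\delta^\varepsilon$-stable, with*
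$$|\pi_{V_i}A|_\delta\le\delta^{-\varepsilon}|A|^{m/d}\qquad(1\le i\le N).$$
*If a probability measure $\sigma$ satisfies $\sigma(B(V,\rho))\le\delta^{-\varepsilon}\rho^\kappa$ for all $V$ and $\rho\ge\delta$, then $\sigma(\mathcal E(A,\varepsilon))\le\delta^\varepsilon$.*

The hypothesis of Theorem 1 is optimal in the following sense.

**Corollary 3.** *For a Borel probability measure $\sigma$ on $\mathrm{Gr}(d,m)$, the following are equivalent.*

*(a) There are $C,\kappa_0>0$ such that $\sigma(\mathcal P_\rho(S))\le C\rho^{\kappa_0}$ for all $\rho>0$ and all proper nonzero $S$.*

*(b) For every $\kappa>0$ there is $\varepsilon>0$ such that $\sigma(\mathcal E(A,\varepsilon))\le\delta^\varepsilon$ for all small $\delta$ and all $\kappa$-diffuse $A$.*

*When they hold, for each $s\in(0,d)$ there is $\varepsilon>0$ such that every Borel set $E\subset\mathbb R^d$ with $\dim_HE\ge s$ satisfies*
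$$\dim_H\pi_VE\ge\frac mds+\varepsilon\qquad\text{for }\sigma\text{-almost every }V.$$

**Corollary 4.** *Let $\theta\mapsto V_\theta\in\mathrm{Gr}(d,m)$ be real analytic on a connected manifold. Let $\sigma$ be the image of a compactly supported probability measure with bounded density. Then (a) holds if and only if each proper nonzero $S$ has $\dim\pi_{V_\theta}S>\frac md\dim S$ for some $\theta$.*

*This condition holds for the family $g\mapsto gV_0$, for any $V_0\in\mathrm{Gr}(d,m)$, whenever $G$ is a connected Lie group acting irreducibly on $\mathbb R^d$ and $\mathfrak g\otimes\mathbb C$ is simple.*

This covers both examples of Bénard and He. For an elementary example, let $E$ be a Borel set of symmetric $3\times3$ matrices with $\dim_HE=s\in(0,6)$. The action of $\mathrm{SL}_3(\mathbb R)$ gives $\dim_H\{Mv:M\in E\}\ge s/2+\varepsilon(s)$ for almost every $v$. No measure on this family is transverse, because every map $M\mapsto Mv$ sends the three-dimensional space $\{M:Me_3=0\}$ into $e_3^\perp$.

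Our argument gives no explicit value of $\varepsilon$.

### Method

We follow the scheme by which Ren [11, §3] handles the non-transverse family $(x,y)\mapsto x+ty$. A few small projections force additive product structure. The remaining projections then become approximate multipliers, and iterated sum-product lifts a thin set of multipliers to a full one. We use this lifting in the form of He's matrix sum-product theorem [7], as in [8].

For Ren's family the product coordinates are given in advance. Our main task is to find them for an arbitrary family. We show that smallness of projections passes to the whole lattice generated by a stable tuple, and that this lattice always contains suitable coordinates. The second fact uses the weight filtration of Haiden, Katzarkov, Kontsevich and Pandit [6]. Sums and intersections of subspaces are discontinuous, so we perform them over a residue field and work in a short range of scales.

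## 2. Tools

**Sum-product theorem** (He [7, Theorem 3]). *Given $u\ge1$, $\kappa>0$ and $\beta<u$, there is $\varepsilon_0>0$ such that the following holds for small $\Delta$. Let $\mathcal A\subset\mathrm{End}(\mathbb R^u)$ and $\Lambda\subset\mathbb R^u$ satisfy:*

1. *both sets lie in the ball $B(0,\Delta^{-\varepsilon_0})$;*
2. *$|\mathcal A|_\rho,\ |\Lambda|_\rho\ge\Delta^{\varepsilon_0}\rho^{-\kappa}$ for all $\rho\ge\Delta$;*
3. *$|\Lambda|_\Delta\le\Delta^{-\beta-\varepsilon_0}$;*
4. *for each proper nonzero subspace $W$ there are $a\in\mathcal A$ and $w\in W\cap B(0,1)$ with $\operatorname{dist}(aw,W)\ge\Delta^{\varepsilon_0}$.*

*Then $|\Lambda+\Lambda|_\Delta+\max_{a\in\mathcal A}|\Lambda+a\Lambda|_\Delta\ge\Delta^{-\varepsilon_0}|\Lambda|_\Delta$.*

We use two standard facts about finite subsets of an abelian group [13]. The first is Ruzsa's inequality $|X+Z||Y|\le|X+Y||Y+Z|$. The second is the Balog–Szemerédi–Gowers theorem. Let $R\ge2$ and $|X|,|Y|\le RK$, and suppose that some set of at least $K^2/R$ pairs in $X\times Y$ has at most $RK$ distinct sums. Then some $X'\subset X$ has $|X'|\ge R^{-O(1)}K$ and $|X'+X'|\le R^{O(1)}K$.

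**Fibre inequality.** For nonempty finite subsets $Y,Z$ of a Euclidean space and a linear map $\Psi$,
$$|\Psi Y|_\rho\le C\,|\Psi Z|_\rho\,\frac{|Y+Z|}{|Z|},\tag{1}$$
where $C$ depends only on the dimensions. Indeed, some $Z'\subset Z$ with $|Z'|\ge|Z|/|\Psi Z|_\rho$ maps into one $\rho$-ball. The translates $y+Z'$ are disjoint when the points $\Psi y$ are $3\rho$-separated.

**Popular points.** Let $\Omega$ be finite, and let subsets $\Omega_V\subset\Omega$, $V\in\Theta$, satisfy $\int_\Theta|\Omega_V|\,d\sigma\ge2\eta|\Omega|$. Put
$$\Omega_0=\{x:\sigma\{V\in\Theta:x\in\Omega_V\}\ge\eta\}.$$
Fubini's theorem gives, for every $B\subset\Omega_0$,
$$\int_\Theta|\Omega_V\cap\Omega_0|\,d\sigma\ge\eta|\Omega|,\qquad \sigma\big\{V\in\Theta:|\Omega_V\cap B|\ge\tfrac\eta2|B|\big\}\ge\tfrac\eta2.\tag{2}$$

## 3. Stable tuples of subspaces

Let $k$ be any field. Throughout this section, $V_1,\dots,V_N$ are $m$-dimensional subspaces of $k^d$ that are **stable**, meaning that
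$$\sum_i\dim(V_i\cap T)<\frac{Nm}d\dim T\qquad(0\ne T\subsetneq k^d).\tag{3}$$

Given a chain $0=T_0\subsetneq\dots\subsetneq T_p=k^d$ and real weights $\lambda_1<\dots<\lambda_p$, put
$$w(V)=\sum_j\lambda_j\big(\dim(V\cap T_j)-\dim(V\cap T_{j-1})\big).$$
If $w(k^d)=0$, summation by parts gives
$$w(V_i)=\sum_{j<p}(\lambda_{j+1}-\lambda_j)\Big(\frac md\dim T_j-\dim(V_i\cap T_j)\Big).$$
The two sides of (3) differ by at least $1/d$. Hence
$$w(k^d)=0\quad\Longrightarrow\quad\sum_iw(V_i)\ge\frac{\lambda_p-\lambda_1}d.\tag{4}$$

The first lemma is a Brascamp–Lieb type inequality with its equality case. The proof is the usual Harder–Narasimhan argument.

**Lemma 5.** *Let $f$ be a bounded real function on the subspaces of $k^d$ with $f(0)=f(k^d)=0$. Suppose that $f$ is submodular:*
$$f(T+T')+f(T\cap T')\le f(T)+f(T').$$
*Then $\sum_if(V_i)\ge0$. If equality holds, then $f\ge0$, and the zeros of $f$ are closed under sums and intersections.*

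*Proof.* Let $\Phi$ be the lower convex envelope on $[0,d]$ of the function $j\mapsto\inf_{\dim T=j}f(T)$. Let $0=d_0<\dots<d_p=d$ be its vertices and $\lambda_1<\dots<\lambda_p$ its slopes. For small $\eta>0$, choose $T_j$ of dimension $d_j$ with $f(T_j)\le\Phi(d_j)+\eta$.

These subspaces are nested. Indeed, let $0<i<j<p$ and $e=d_i-\dim(T_i\cap T_j)$. Submodularity gives
$$\Phi(d_i-e)+\Phi(d_j+e)\le\Phi(d_i)+\Phi(d_j)+2\eta.$$
By convexity, $e(\lambda_{j+1}-\lambda_i)\le2\eta$, so $e=0$.

For any $V$, put $v_j=\dim(V\cap T_j)-\dim(V\cap T_{j-1})$. Then
$$f(V\cap T_j)-f(V\cap T_{j-1})\ge f\big((V\cap T_j)+T_{j-1}\big)-f(T_{j-1})\ge\lambda_jv_j-\eta.$$
Thus $f(V)\ge w(V)-p\eta$. Also $w(k^d)=\Phi(d)-\Phi(0)=0$. Applying (4) and letting $\eta\to0$ gives $\sum_if(V_i)\ge(\lambda_p-\lambda_1)/d\ge0$.

If the sum vanishes, then $p=1$, so $\Phi=0$ and $f\ge0$. The assertion about zeros follows from submodularity. ∎

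Now let $L$ be a lattice of subspaces, that is, a family closed under sums and intersections, containing $0$, $k^d$ and all the $V_i$. An *atom* is a minimal nonzero element of $L$. The *length* of $L$ is the number of steps in a maximal chain.

**Lemma 6.** *Every element of $L$ is a sum of atoms.*

*Proof.* For $U\subset W$ in $L$, call the interval $[U,W]$ *split* if $W$ is the sum of $U$ and some elements of $L$ that cover $U$, meaning that they are minimal strictly above $U$. In a modular lattice of finite length, this is equivalent to the interval being complemented, and it passes to subintervals. We note two closure properties.

- If $[U,W]$ and $[U',W']$ are split, so is $[U+U',W+W']$. Indeed, if $P$ covers $U$, then $P+U'$ covers or equals $U+U'$, and symmetrically.
- If $[U,W]$ is split and $V\in L$, then $[U\cap V,W\cap V]$ is split. It is isomorphic to the subinterval $[U,U+(W\cap V)]$.

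It suffices to show that $[0,k^d]$ is split. We use the weight filtration of [6], constructing it directly.

A chain $0=T_0\subsetneq\dots\subsetneq T_p=k^d$ in $L$ and weights $\lambda_1\le\dots\le\lambda_p$ define a filtration $F_\lambda=\sum_{\lambda_j\le\lambda}T_j$. Call it *admissible* if $[F_{\lambda-1},F_\lambda]$ is split for every $\lambda\in\mathbb R$. Equivalently, $\lambda_j-\lambda_i\ge1$ whenever $i\le j$ and $[T_{i-1},T_j]$ is not split. A maximal chain with weights $1,2,\dots$ is admissible.

Choose an admissible filtration minimizing the energy
$$\sum_j\lambda_j^2\dim(T_j/T_{j-1}).$$
The minimum exists. There are finitely many possibilities for the dimensions and the list of constraints, and for each possibility we minimize a coercive function on a closed set. After merging equal weights, we may assume $\lambda_1<\dots<\lambda_p$. Translating all weights preserves admissibility, so minimality gives $w(k^d)=0$.

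For $V\in L$ and small $t>0$, the filtration
$$F'_\lambda=F_\lambda+(V\cap F_{\lambda+t})$$
is admissible by the closure properties. It moves $\dim(V\cap T_j)-\dim(V\cap T_{j-1})$ dimensions from weight $\lambda_j$ to weight $\lambda_j-t$. The energy changes by $-2t\,w(V)+t^2\dim V$. Therefore $w(V)\le0$ for every $V\in L$.

By (4), $p=1$. Admissibility now says that $[0,k^d]$ is split. ∎

**Lemma 7.** *Let $r$ be the length of $L$. Then $r\ge2$ and $k^d=E_1\oplus\dots\oplus E_r$, where the $E_j$ are atoms of a common dimension $u$. There are $u\times d$ matrices $g_j$ with row spaces $E_j$, and a tree on $\{1,\dots,r\}$, such that the row space of $g_i+g_j$ belongs to $L$ for every edge $ij$.*

*Proof.* By Lemma 6, $k^d$ is a direct sum of atoms. Their number is $r$ by the Jordan–Hölder theorem, and $r\ge2$ because $0<m<d$. Write $E_J=\sum_{j\in J}E_j$, and let $p_j$ be the projections of the decomposition.

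Let $F$ be an atom. Both $F\cap\ker p_j$ and $p_jF=(F+\ker p_j)\cap E_j$ belong to $L$. So $p_j|_F$ is either zero or an isomorphism onto $E_j$. Join $i\ne j$ by an edge if both $p_i$ and $p_j$ are nonzero on some atom $F$. In that case
$$(p_i+p_j)F=(F+E_{\{i,j\}^c})\cap(E_i+E_j)\in L$$
is the graph of an isomorphism $E_i\to E_j$.

Suppose that no edge joins some proper nonempty set $J$ to $J^c$. Then every atom lies in $E_J$ or $E_{J^c}$. Lemma 6 gives $\dim(V_i\cap E_J)+\dim(V_i\cap E_{J^c})=m$ for all $i$, contradicting (3).

So there is a spanning tree. Transport a basis of $E_1$ along it using the isomorphisms above, and take the resulting bases as the rows of the $g_j$. ∎

## 4. Proof of Theorem 2

Suppose the theorem fails for some $N,\kappa$. Take a sequence of counterexamples with $\varepsilon_n,\delta_n\to0$, and fix a nonprincipal ultrafilter on the indices. Sets, subspaces and scales now denote sequences, and we omit the index. Statements about them are understood to hold for almost all indices, and limits are taken along the ultrafilter.

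Write $a\lesssim b$ if $a\le\delta^{-\eta}b$ for every fixed $\eta>0$. Write $a\approx b$ if $a\lesssim b\lesssim a$. A subset $Y'$ of a finite set $Y$ is *large* if $|Y'|\approx|Y|$.

An estimate proved for every sequence of choices $V\in\Theta$ holds uniformly over $\Theta$: apply it to a nearly worst choice at each index. Subsets depending on $V$ are always selected from finitely many possibilities by Borel conditions, so they can be chosen measurably.

### Step 1. A field for exact linear algebra

The ultrapower ${}^*\mathbb R$ is a real closed field. It contains the ring $\mathcal O=\{x:|x|\lesssim1\}$, whose units are the elements with $|x|\approx1$. The non-units form the ideal
$$\mathfrak m=\{x:|x|\le\delta^c\text{ for some fixed }c>0\}.$$

Let $k$ be a maximal subfield of $\mathcal O$ containing $\mathbb R$. We recall the standard proof that $\mathcal O=k\oplus\mathfrak m$. Elements of ${}^*\mathbb R$ algebraic over $k$ lie in $\mathcal O$, by the bound for roots in terms of coefficients. They therefore lie in $k$, and so $k$ is real closed. Suppose $x\in\mathcal O$ and $x-a$ is a unit for every $a\in k$. Then each $(x-a)^2+b^2$ with $a,b\in k$ is a unit too. Thus every nonzero polynomial over $k$ takes a unit value at $x$. This gives $k\subsetneq k(x)\subset\mathcal O$, a contradiction.

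We obtain a reduction homomorphism $\mathcal O\to k$. For a sequence $V$ of real subspaces, the reduction of $\pi_V$ is a symmetric idempotent with the same trace. It is the orthogonal projection onto a subspace $\bar V\subset k^d$ of the same dimension. Conversely, each subspace of $k^d$ can be regarded as a sequence of real subspaces, by choosing representatives for a basis. With this convention,
$$\|\pi_V-\pi_{\bar V}\|\le\delta^{c(V)}\quad\text{for some fixed }c(V)>0.\tag{5}$$

For a subspace $S\subset k^d$, (5) gives $\operatorname{rk}_{\delta^\varepsilon}(V_i,S)\le\dim\pi_{\bar V_i}S$, since $\varepsilon\to0$. Hence
$$\sum_{i\le N}\dim\pi_{\bar V_i}S>\frac{Nm}d\dim S\qquad(0\ne S\subsetneq k^d).\tag{6}$$
As $\dim\pi_{\bar V_i}S=m-\dim(\bar V_i\cap S^\perp)$, the tuple $\bar V_1,\dots,\bar V_N$ is stable in the sense of (3).

### Step 2. Choosing the lattice and the scales

For $V\in\mathcal E(A,\varepsilon)$, choose a witnessing subset $A_V$. Replace $A$ by its set of popular points, using (2) with $\eta=\delta^{2\varepsilon}/2$.

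Consider all finite lists $V_1,\dots,V_{N'}$ in $\mathrm{Gr}(d,m)$, extending $V_1,\dots,V_N$, for which some large $B\subset A$ satisfies
$$|\pi_{V_i}B|_\delta\lesssim|A|^{m/d}\qquad(i\le N').$$
Choose one for which the lattice $L$ generated by $0,k^d,\bar V_1,\dots,\bar V_{N'}$ has **maximal length** $r$. This is possible because lengths are at most $d$. Replace $A$ by the corresponding $B$, and put $c=\min_{i\le N'}c(V_i)$.

Next we make $A$ uniform. Put $\ell=\lceil\sqrt{\log(1/\delta)}\rceil$. For $t\in[0,1]$, let $\mathcal D_t$ be the partition of $\mathbb R^d$ into dyadic cubes of side $2^{-\ell j}\approx\delta^t$, where $j=\lfloor t\log_2(1/\delta)/\ell\rfloor$. Pigeonhole from the finest level to the coarsest, so that all occupied cubes of a given level contain equally many points. This loses a factor $O(\ell)$ at each level, and so leaves a large subset, which we again call $A$.

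Replace each $A_V$ by $A_V\cap A$. By (2), there is a set $\Theta$ with $\sigma(\Theta)\approx1$ such that
$$|A_V|\approx|A|,\qquad|\pi_VA_V|_\delta\lesssim|A|^{m/d}\qquad(V\in\Theta).$$

Define $h(t)$ by requiring that $A$ meet $\approx\delta^{-h(t)}$ cubes of $\mathcal D_t$. Then $h$ is nondecreasing and $d$-Lipschitz, $h(0)=0$, and $|A|\approx\delta^{-h(1)}$. Diffuseness gives $h(t_*)\ge\kappa$ at $t_*=1-h(1)/d$.

We claim that there is an interval $I_0=[t_0,t_1]\subset[0,1]$ with $0<t_1-t_0\le c$, and numbers $\kappa'>0$ and $\alpha\in(0,1)$, such that
$$h(t)-h(t_0)\ge\kappa'(t-t_0)\quad(t\in I_0),\qquad h(t_1)-h(t_0)=\alpha d(t_1-t_0).\tag{7}$$

Let $a$ minimize $h(t)-\kappa t/2$ on $[0,1]$. This function vanishes at $0$ and is positive for $t\ge t_*$, so $a<t_*$. Hence $h(1)-h(a)<d(1-a)$. Let $b<1$ be the largest $t\ge a$ with $h(t)-h(a)=d(t-a)$, and take
$$t_0=\max(a,b-c/2),\qquad t_1=\min(1,b+c/2).$$
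The choice of $b$ gives $\alpha<1$. If $t_0=a$, the first part of (7) holds with $\kappa'=\kappa/2$. Otherwise $h$ has slope $d$ on at least the first half of $I_0$, and it holds with $\kappa'=d/2$. This proves the claim.

### Step 3. All projections in the lattice are small

Fix $V\in\Theta$, and let $X$ be uniformly distributed on any large subset of $A_V$. For an interval $I=[s,t]\subset[0,1]$ and a sequence $U$ of subspaces, put
$$f_I(U)=\lim\frac{H\big(\mathcal D_t(\pi_UX)\mid\mathcal D_s(X)\big)}{\log(1/\delta)}-\frac{\dim U}{d}\big(h(t)-h(s)\big).$$
Here $H$ is Shannon entropy and $\mathcal D_t(x)$ is the cube containing $x$. These bounded functions have the following properties.

**(i)** We have $f_I(0)=f_I(k^d)=0$. Indeed, $\mathcal D_t(X)$ takes $\lesssim\delta^{-h(t)}$ values, each with probability $\lesssim\delta^{h(t)}$.

**(ii)** If $|I|\le c(U)$, then $f_I(U)=f_I(\bar U)$. Given $\mathcal D_s(X)$, the vector $(\pi_U-\pi_{\bar U})X$ is determined up to an error $\lesssim\delta^t$.

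**(iii)** The function $f_I$ is submodular on subspaces of $k^d$. For such subspaces $T,T'$, there are matrices $P,P'$ over $k$ with $\pi_{T+T'}=P\pi_T+P'\pi_{T'}$. Their norms are $\lesssim1$. So the variables $Y=\mathcal D_t(\pi_TX)$ and $Y'=\mathcal D_t(\pi_{T'}X)$ together determine $\mathcal D_t(\pi_{T+T'}X)$ up to $\lesssim1$ choices. Each separately determines $Z=\mathcal D_t(\pi_{T\cap T'}X)$ up to $O(1)$ choices. Now apply
$$H(Y,Y',Z)+H(Z)\le H(Y,Z)+H(Y',Z)$$
conditionally on $\mathcal D_s(X)$.

**(iv)** For every finite partition of $[0,1]$ into intervals,
$$\sum_If_I(U)\le0\qquad\text{for }U\in\{V_1,\dots,V_{N'},V\}.$$
Indeed, $\mathcal D_s(X)$ determines $\mathcal D_s(\pi_UX)$ up to $O(1)$ choices. By the chain rule, the conditional entropies sum to at most $H(\mathcal D_1(\pi_UX))+O(1)$. This is at most $(\frac mdh(1)+o(1))\log(1/\delta)$.

Take any partition of mesh at most $c$. By (i)–(iii) and Lemma 5, $\sum_{i\le N}f_I(V_i)\ge0$ on each of its intervals. By (iv), equality holds on each. Lemma 5 therefore gives $f_I\ge0$ on all subspaces of $k^d$ whenever $|I|\le c$.

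Using (ii) and (iv) again, we get $f_I(\bar V_i)=0$ for all $i\le N'$. The zeros form a lattice, so $f_{I_0}=0$ on $L$.

Finally, use a partition consisting of $I_0$ and intervals of length at most $\min(c,c(V))$. On the latter intervals, $f_I(V)=f_I(\bar V)\ge0$. So (iv) gives $f_{I_0}(V)\le0$. We have proved
$$f_{I_0}(U)\le0\qquad(U\in L\cup\{V\}).\tag{8}$$

### Step 4. Passing to one cube

Apply Lemma 7 to $L$. Let $\mathcal F\subset L$ be the finite family consisting of the $E_j$, the row spaces of $g_i+g_j$ for the edges of the tree, and $\bar V_1,\dots,\bar V_N$.

Let $\Delta\approx\delta^{t_1-t_0}$ be the ratio of the side lengths in $\mathcal D_{t_1}$ and $\mathcal D_{t_0}$. The meaning of $\lesssim$ is unchanged if $\delta$ is replaced by $\Delta$.

Fix $V\in\Theta$ and $U\in\mathcal F\cup\{V\}$, and let $H_0$ be the conditional entropy appearing in $f_{I_0}(U)$. By Markov's inequality, with probability at least $1/(H_0+1)\approx1$, the cell $\mathcal D_{t_1}(\pi_UX)$ has conditional probability at least $e^{-H_0-1}$. For each cube of $\mathcal D_{t_0}$ there are at most $e^{H_0+1}$ such cells.

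Since (8) holds on every large subset of $A_V$, we may make this restriction successively for each $U$. We obtain a large $A'_V\subset A_V$ such that
$$|\pi_U(A'_V\cap Q)|_{\delta^{t_1}}\lesssim\Delta^{-\alpha\dim U}\qquad(Q\in\mathcal D_{t_0},\ U\in\mathcal F\cup\{V\}).$$

By averaging, some occupied $Q\in\mathcal D_{t_0}$ satisfies $\int_\Theta|A'_V\cap Q|\,d\sigma\gtrsim|A\cap Q|$. Rescale $Q$ to the unit cube. Let $\Omega$ be the set of rescaled centres of the $\mathcal D_{t_1}$-cubes meeting $A\cap Q$, and define $\Omega_V$ in the same way from $A'_V\cap Q$. The set $\Omega$ is $\Delta$-separated. By uniformity and (7),
$$|\Omega|\approx\Delta^{-\alpha d},\qquad|\Omega\cap B(x,\rho)|\lesssim\rho^{\kappa'}|\Omega|\quad(\Delta\le\rho\le1).\tag{9}$$
Moreover $\int_\Theta|\Omega_V|\,d\sigma\gtrsim|\Omega|$, and
$$|\pi_U\Omega_V|_\Delta\lesssim\Delta^{-\alpha\dim U}\qquad(U\in\mathcal F\cup\{V\}).\tag{10}$$

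Let $\Omega_0$ be the set of popular points from (2), with $\eta\approx1$. Choose $V_*\in\Theta$ such that $B=\Omega_0\cap\Omega_{V_*}$ is large. Then $B$ satisfies the bound (10) for every $U\in\mathcal F$.

### Step 5. Additive structure

Put $K=\Delta^{-\alpha u}$, so that $|\Omega|\approx K^r$. Stack $g_1,\dots,g_r$ to form $g\in\mathrm{GL}_d(k)$. Both $g$ and $g^{-1}$ have norm $\lesssim1$. Let
$$\phi(x)=(\phi_1(x),\dots,\phi_r(x))\in(\Delta\mathbb Z^u)^r$$
be a nearest grid point to $gx$. The fibres of $\phi$ in $\Omega$ have size $\lesssim1$. By (10),
$$|\phi_j(B)|\lesssim K\ \text{ for all }j,\qquad|(\phi_i+\phi_j)(B)|\lesssim K\ \text{ for all edges }ij.$$
Since $|\phi(B)|\approx K^r$, we also have $|(\phi_i,\phi_j)(B)|\approx K^2$ for $i\ne j$. All these estimates persist on large subsets of $B$.

For $j=1,\dots,r$ in turn, do the following. Discard the fibres of $\phi_j$ in $B$ that have less than half the average size. Choose a neighbour $i$ of $j$, and apply the Balog–Szemerédi–Gowers theorem to the set of pairs $(\phi_j,\phi_i)(B)$. This gives $\Lambda_j\subset\phi_j(B)$ with
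$$|\Lambda_j|\approx K,\qquad|\Lambda_j+\Lambda_j|\lesssim K.$$
Replace $B$ by $B\cap\phi_j^{-1}(\Lambda_j)$. This subset is large because the small fibres were discarded.

At the end, $\phi(B)$ is a large subset of $\Pi=\Lambda_1\times\dots\times\Lambda_r$, and $|\Pi+\Pi|\lesssim|\Pi|$. Apply (1) with $Y=\Pi$, $Z=\phi(B)$ and $\Psi(x)=x_i+x_j$. It gives $|\Lambda_i+\Lambda_j|\lesssim K$ for every edge. Put $\Lambda=\Lambda_1$. Ruzsa's inequality along the tree gives
$$|\Lambda+\Lambda_j|\lesssim K\ \text{ for all }j,\qquad\text{and hence}\qquad|\Lambda^r+\Pi|\lesssim K^r,\tag{11}$$
where $\Lambda^r$ is the Cartesian power.

By (1) and (11), $|\Lambda_j|_\rho\lesssim|\Lambda|_\rho$. By (9), $|\Pi|_\rho\gtrsim|B|_\rho\gtrsim\rho^{-\kappa'}$. Therefore
$$|\Lambda|_\rho\gtrsim\rho^{-\kappa'/r}\qquad(\Delta\le\rho\le1).\tag{12}$$

Since $B\subset\Omega_0$, (2) provides $\Theta'\subset\Theta$ with $\sigma(\Theta')\approx1$ such that $B\cap\Omega_V$ is large for all $V\in\Theta'$. Put $\Theta''=\Theta'\cup\{\bar V_1,\dots,\bar V_N\}$.

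Apply (1) with $Y=\Lambda^r$ and $\Psi=\pi_Vg^{-1}$. Take $Z=\phi(B\cap\Omega_V)$ when $V\in\Theta'$, and $Z=\phi(B)$ when $V=\bar V_i$. By (10) and (11),
$$|\pi_Vg^{-1}\Lambda^r|_\Delta\lesssim\Delta^{-\alpha m}\qquad(V\in\Theta'').\tag{13}$$

### Step 6. Projections become multipliers

Fix $V\in\Theta''$, and let $L'$ be the lattice generated by $L$ and $\bar V$. Then $L'$ has length $r$. This is clear for $V=\bar V_i$. For $V\in\Theta'$ it follows from the maximality in Step 2, since the set $A_V$ shows that $V$ can be added to the list. In particular, each $E_j$ remains an atom of $L'$.

Choose a maximal $J\subset\{1,\dots,r\}$ with $\bar V\cap E_J=0$. For $j\notin J$, the subspace $(\bar V+E_J)\cap E_j$ is a nonzero element of $L'$, and so equals $E_j$. Thus
$$k^d=\bar V\oplus E_J.$$
It follows that $q=m/u$ is an integer and $|J|=r-q$.

Let $R_V$ be an $m\times d$ matrix whose rows form an orthonormal basis of $V$. Stack $R_V$ with the $g_j$ for $j\in J$. The resulting square matrix has invertible reduction, so its determinant is a unit of $\mathcal O$. Divide $R_Vg^{-1}$ into $r$ block columns of width $u$. Multiplying the square matrix on the right by $g^{-1}$ shows that the $q$ block columns outside $J$ form a matrix with determinant of size $\approx1$.

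For each $V\in\Theta''$, let $P_V$ be a submatrix of $R_Vg^{-1}$, consisting of $q$ block columns, whose determinant is largest in absolute value. Put
$$C_V=P_V^{-1}R_Vg^{-1}.$$
Uniformly in $V$, the matrices $P_V$, $P_V^{-1}$ and $C_V$ have norm $\lesssim1$. The matrix $C_V$ is a $q\times r$ array of $u\times u$ blocks, and $q$ of its block columns form the identity. By (13),
$$|C_V\Lambda^r|_\Delta\lesssim K^q.$$

Let $\mathcal A$ be the set of all blocks of all the matrices $C_V$ with $V\in\Theta''$. We claim that
$$|\Lambda+a\Lambda|_\Delta\lesssim K\qquad(a\in\mathcal A).\tag{14}$$
This is clear for blocks in the identity columns. For any other block $a$, vary the input coordinates belonging to the identity columns and to the column of $a$, and fix the others. In the resulting subset of $C_V\Lambda^r$, the coordinate corresponding to the row of $a$ ranges over a translate of $\Lambda+a\Lambda$. The fibre over each of its values contains a translate of the $\Delta$-separated set $\Lambda^{q-1}$. Hence $|\Lambda+a\Lambda|_\Delta K^{q-1}\lesssim K^q$, which proves (14).

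### Step 7. The contradiction

First we show that $\mathcal A$ is not concentrated. Let $V,V'\in\Theta'$. Since $R_V=P_VC_Vg$ and $C_{V'}g$ vanishes on $V'^\perp$,
$$\|\pi_V-\pi_{V'}\|=\|R_V(1-\pi_{V'})\|\lesssim\|C_V-C_{V'}\|.$$
Each $C_V$ has at most $d^2$ blocks. So $\Theta'$ is covered by $|\mathcal A|_\rho^{d^2}$ balls of radius $\lesssim\rho$. As $\sigma(\Theta')\approx1$, the hypothesis on $\sigma$ gives
$$|\mathcal A|_\rho\gtrsim\rho^{-\kappa/d^2}\qquad(\Delta\le\rho\le1).\tag{15}$$

Let $\varepsilon_0$ be given by the sum-product theorem for dimension $u$, exponent $\min(\kappa/d^2,\kappa'/r)$, and $\beta=\alpha u<u$. Conditions 1–3 of that theorem follow from the norm bounds, (12), (15), and $|\Lambda|\approx\Delta^{-\alpha u}$.

Suppose that condition 4 fails, for a sequence $W$ of proper nonzero subspaces of $\mathbb R^u$. Then $(1-\pi_W)a\pi_W$ has entries in $\mathfrak m$ for every $a\in\mathcal A$.

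Each $C_{\bar V_i}$ has entries in $k$, because its row space is defined over $k$ and it contains the $m\times m$ identity as a submatrix. Reducing modulo $\mathfrak m$, we find that all its blocks preserve $\bar W$. So $C_{\bar V_i}(\bar W^r)\subset\bar W^q$. The proper nonzero subspace $S=g^{-1}(\bar W^r)$ of $k^d$ therefore satisfies
$$\dim\pi_{\bar V_i}S\le q\dim\bar W=\frac md\dim S\qquad(i\le N).$$
This contradicts (6), so condition 4 holds.

The sum-product theorem now contradicts (11) and (14). This proves Theorem 2. ∎

## 5. Proof of Theorem 1

The sets $\mathcal P_\rho(S)$ form a semialgebraic family, so their VC dimension is bounded in terms of $d$. The Vapnik–Chervonenkis theorem [14] therefore gives $N=N(d)$ with the following property. For $N$ independent samples from any probability measure, with probability at least $1/2$, the empirical frequency of every $\mathcal P_\rho(S)$ is within $1/(2d^2)$ of its measure.

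Let $\varepsilon$ be small, and suppose $\sigma(\mathcal E(A,\varepsilon))>\delta^\varepsilon$. Choose witnessing sets $A_V$, and let $A_0$ be the set of popular points for $\eta=\delta^{2\varepsilon}/2$. By (2), $|A_0|\ge\eta|A|$.

For $x\in A_0$, let $\sigma_x$ be $\sigma$ conditioned on $\{V\in\mathcal E(A,\varepsilon):x\in A_V\}$. Put $\rho=\delta^{4\varepsilon/\kappa}$. For small $\delta$ and all proper nonzero $S$,
$$\sigma_x(\mathcal P_\rho(S))\le2\delta^\varepsilon\le\frac1{2d^2}.$$
Thus, with $\sigma_x^{\otimes N}$-probability at least $1/2$, every such $\mathcal P_\rho(S)$ contains at most $N/d^2$ of the samples $V_i$. Such a tuple is $\rho$-stable: for $j=\dim S$ we have $mj+1<d^2$, and so
$$\sum_i\operatorname{rk}_\rho(V_i,S)\ge N(1-d^{-2})\frac{mj+1}d>\frac{Nmj}d.$$

By Fubini's theorem, there is a $\rho$-stable tuple for which
$$B=A_0\cap A_{V_1}\cap\dots\cap A_{V_N}$$
satisfies $|B|\ge\frac12\eta^{N+1}|A|$.

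For small $\varepsilon$, the set $B$ is $\kappa/2$-diffuse. For a suitable $C=C(d,\kappa)$, the tuple is $\delta^{C\varepsilon}$-stable and $|\pi_{V_i}B|_\delta\le\delta^{-C\varepsilon}|B|^{m/d}$ for all $i$. Since $B\subset A_0$, (2) also gives $\sigma(\mathcal E(B,C\varepsilon))>\delta^{C\varepsilon}$.

Finally, the ball of radius $\tau$ about $V$ lies in $\mathcal P_\tau(V^\perp)$, so $\sigma$ satisfies the ball condition of Theorem 2. That theorem, applied with $\kappa/2$, gives a contradiction when $\varepsilon$ is small enough. ∎

## 6. Proofs of the corollaries

### Corollary 3

Theorem 1 shows that (a) implies (b).

Conversely, let $0<j=\dim S<d$, and let $A$ be a maximal $\delta$-separated subset of the unit ball of $S$. A ball of radius $\delta|A|^{1/d}$ contains $O(\delta^{j(1-j/d)}|A|)$ of its points. So $A$ is $\frac13$-diffuse for small $\delta$. Every $V\in\mathcal P_\delta(S)$ has
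$$|\pi_VA|_\delta=O(\delta^{-mj/d})=O(|A|^{m/d}),$$
and is therefore exceptional. Thus (b) gives $\sigma(\mathcal P_\delta(S))\le\delta^\varepsilon$ for all small $\delta$, uniformly in $S$. This is (a).

For the dimension bound, put $\gamma=(m-ms/d)/3$ and $\kappa=\gamma s/(4d)$, and take $\varepsilon\le\gamma$ from (b). Fix $s'$ with $\max(s/2,s-\varepsilon/2)<s'<s$. After rescaling, $E\cap B(0,1/2)$ carries an $s'$-Frostman probability measure $\nu$.

For $\delta=2^{-n}$, sort the dyadic $\delta$-cubes of mass at least $\delta^{d+1}$ into $O(n)$ classes of comparable mass. Discard the lighter cubes and the classes of total mass below $n^{-4}$. The discarded mass is $O(n^{-3})$. The set $A$ of centres of any remaining class satisfies
$$|A\cap B(x,\rho)|=O(n^4\rho^{s'}|A|)\qquad(\rho\ge\delta).$$
In particular $|A|\ge\delta^{-s'+o(1)}$.

If $|A|\le\delta^{-d+\gamma}$, then $A$ is $\kappa$-diffuse for large $n$. By (b) and the Borel–Cantelli lemma, almost every $V$ avoids $\mathcal E(A,\varepsilon)$ for all these classes once $n$ is large. If $|A|>\delta^{-d+\gamma}$, counting points in fibres gives $|\pi_VA'|_\delta\ge\delta^{-m+\gamma+\varepsilon+o(1)}$ for every $V$ and every $A'\subset A$ with $|A'|\ge\delta^\varepsilon|A|$.

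A set of $\nu$-mass at least $n^{-2}$ meets a proportion at least $\delta^\varepsilon$ of the cubes in some remaining class. Hence, for almost every $V$ and all large $n$, its projection has $2^{-n}$-covering number at least $2^{n\beta}$, where $\beta=ms/d+\varepsilon/3$.

If $\dim_H\pi_VE<\beta$, we could cover $\pi_VE$ by balls of arbitrarily small dyadic radii $\rho_i$ with $\sum\rho_i^\beta<1$. For some large $n$, the balls of radius $2^{-n}$ would have a preimage of mass at least $n^{-2}$, although they number fewer than $2^{n\beta}$. This is a contradiction, so $\dim_H\pi_VE\ge\beta$. ∎

### Corollary 4: analytic families

The condition is clearly necessary. For sufficiency, put $j=\lfloor m\dim S/d\rfloor+1$, and let $F_S(\theta)$ be the sum of the squares of the $j\times j$ minors of $\pi_{V_\theta}\pi_S$. If $V_\theta\in\mathcal P_\rho(S)$, then $F_S(\theta)=O(\rho^2)$.

As $S$ varies, the $F_S$ form a compact set of nonzero elements in one finite-dimensional space of analytic functions. For such a space, and a compact set of parameters, there are $C,\gamma>0$ such that $\{|F|\le\tau\|F\|\}$ has volume at most $C\tau^\gamma$ for all $F\ne0$ and $\tau>0$; this follows from [9, Proposition 3.4]. Condition (a) follows.

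### Corollary 4: representations

Define
$$\psi(T)=\frac md\dim T-\min_{g\in G}\dim(gV_0\cap T).$$
Taking $T=S^\perp$, we must show that $\psi(T)>0$ for every proper nonzero $T$.

For each $T$, the minimum is attained on a dense open subset of $G$. It follows that $\psi$ is submodular. Its minimizers are therefore closed under sums. The largest minimizer is $G$-invariant, so it is $0$ or $\mathbb R^d$. Hence $\psi\ge0$. This non-strict inequality is of the kind proved in [1]; it remains to exclude equality.

Suppose that $\psi$ vanishes on a proper nonzero subspace, and choose a minimal such $T$. The zeros of $\psi$ form a $G$-invariant lattice, and the translates of $T$ are atoms of this lattice that span $\mathbb R^d$. So $\mathbb R^d=T_1\oplus\dots\oplus T_p$ for some translates $T_j$ of $T$, with $p\ge2$. For generic $g$, counting dimensions gives $gV_0=\bigoplus_j(gV_0\cap T_j)$. By continuity, the algebra
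$$\mathcal R=\{x\in\mathrm{End}(\mathbb R^d):x(gV_0)\subset gV_0\text{ for all }g\in G\}$$
contains the projection $e$ onto $T_1$ along the other summands.

The group $G$ normalizes $\mathcal R$. The subspace $\operatorname{rad}(\mathcal R)\mathbb R^d$ is proper and invariant, so it is zero. Thus $\mathcal R$ is semisimple and its derivations are inner. Each $X\in\mathfrak g$ therefore acts as $a(X)+b(X)$, with a unique $a(X)\in[\mathcal R,\mathcal R]$ and with $b(X)$ commuting with $\mathcal R$. The maps $a$ and $b$ are commuting representations of $\mathfrak g$.

The Casimir operators of $a$, $b$ and $a+b$ commute with $G$ and have real eigenvalues. By irreducibility they are scalars. So $\sum_ia(X_i)b(X^i)$ is a scalar, where $(X_i)$ and $(X^i)$ are dual bases for the Killing form. Its trace is zero, because $\operatorname{tr}([x,y]b(X))=0$ for $x,y\in\mathcal R$. Thus it vanishes.

The kernel of the map $X\otimes Y\mapsto a(X)b(Y)$ is then a nonzero $\mathfrak g\oplus\mathfrak g$-submodule of $\mathfrak g\otimes\mathfrak g$. This module is irreducible because $\mathfrak g\otimes\mathbb C$ is simple. Hence $a(\mathfrak g)b(\mathfrak g)=0$. The span of $b(\mathfrak g)\mathbb R^d$ is $G$-invariant, so $a=0$ or $b=0$.

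If $a=0$, then $e$ commutes with $G$, and $T_1$ is invariant. If $b=0$, then $\mathfrak g$ acts through $\mathcal R$, and $V_0$ is invariant. Both contradict irreducibility. ∎
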